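# Volume-preserving diffeomorphisms in dimension at least three: boundedness and the classification of quasimorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 3$. We prove that the identity component of the volume-preserving diffeomorphism group is uniformly perfect, and bounded in every conjugation-invariant norm, for the finite-volume $n$-ball and for every closed simply connected $n$-manifold. This answers a question of Burago, Ivanov and Polterovich. For an arbitrary closed $n$-manifold we determine all homogeneous quasimorphisms on this group: modulo homomorphisms, they come from the fundamental group. In particular, in dimension at least four, Shelukhin's quasimorphism never extends to volume-preserving isotopies. We also prove that $\mathrm{Diff}_0(M)$ is uniformly perfect and bounded for every closed $4$-manifold.

## 1. Introduction

Let $\mathrm{Diff}_0(M)$ be the identity component of the group of compactly supported smooth diffeomorphisms of a connected manifold $M$. Given a volume form $\Omega$, let $\mathrm{Diff}_0(M,\Omega)$ be its volume-preserving analogue, and let $\mathcal G(M)$ be the universal cover of $\mathrm{Diff}_0(M,\Omega)$.

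A group is *uniformly perfect* if its commutator length $\mathrm{cl}$ is finite and bounded. The supremum of $\mathrm{cl}$ is the *commutator width*. A group is *bounded* if every conjugation-invariant norm on it is bounded; the same then holds for pseudo-norms. Either property forces the space $\mathrm{QM}(G)$ of homogeneous quasimorphisms to vanish.

### Previous results

Symplectic transformation groups carry many quasimorphisms, even when the manifold is simply connected [BG, EP, GG]. Shelukhin [Sh] constructed a non-zero one on $\widetilde{\mathrm{Ham}}(M,\omega)$ for every closed symplectic manifold. Kawasaki, Kimura, Maruyama, Matsushita and Mimura [K1] proved that for certain manifolds it does not extend to $\widetilde{\mathrm{Symp}}_0$. They used this to distinguish the symplectic group from the volume-preserving group cohomologically, and gave an extension criterion in [K2].

Much less was known on the volume-preserving side. In dimension at least three, the known quasimorphisms come from the flux homomorphism
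$$\mathrm{Flux}\colon\mathcal G(M)\to H^{n-1}_c(M;\mathbb R)\cong H_1(M;\mathbb R)$$
and from the following construction of Polterovich [Po] (see also [BM]). Join a base point to every $x\in M$ by a measurable family of paths whose lengths are bounded on compact sets. Closing up the trajectory of $x$ under $f\in\mathcal G(M)$ gives a class $\gamma(f,x)\in\pi_1M$. For $\psi\in\mathrm{QM}(\pi_1M)$ put
$$\mathrm{Pol}_\psi(f)=\lim_{k\to\infty}\frac1k\int_M\psi(\gamma(f^k,x))\,\Omega .$$
This homogeneous quasimorphism is independent of the choices and compatible with open inclusions. If $\psi$ is a homomorphism, extended linearly to $H_1(M;\mathbb R)$, then $\mathrm{Pol}_\psi=\psi\circ\mathrm{Flux}$ with the appropriate sign convention [Is].

Burago, Ivanov and Polterovich [BIP] asked whether $\mathrm{Diff}_0(M,\Omega)$ has an unbounded conjugation-invariant norm when $M$ is a sphere or a finite-volume ball of dimension $n\ge3$. The problem list [NY] records as open whether $\mathrm{Diff}_0(S^3,\Omega)$ is uniformly perfect, and whether it has any non-trivial quasimorphism.

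Without a volume form, $\mathrm{Diff}_0(M)$ is uniformly perfect and bounded for closed manifolds of dimension other than $2$ and $4$ [BIP, T1, T2]. This fails for orientable surfaces of positive genus [BHW]. In dimension four it was known for manifolds without $2$-handles; see the summary in [FRY].

### New results

**Theorem A.** *Let $n\ge3$. Let $(M,\Omega)$ be an open $n$-ball of finite volume or a closed simply connected $n$-manifold. Then $\mathcal G(M)$ and $\mathrm{Diff}_0(M,\Omega)$ are bounded and uniformly perfect. Their commutator width is bounded in terms of $n$ alone.*

**Theorem B.** *Let $(M,\Omega)$ be closed and connected, of dimension $n\ge3$. Every homogeneous quasimorphism on $\mathcal G(M)$ is uniquely of the form*
$$\mathrm{Pol}_\psi+\chi\circ\mathrm{Flux},$$
*where $\psi\in\mathrm{QM}(\pi_1M)$ and $\chi\colon H_1(M;\mathbb R)\to\mathbb R$ is additive and vanishes on integral classes. In particular,*
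$$\mathrm{QM}(\mathcal G(M))/\mathrm{Hom}(\mathcal G(M),\mathbb R)\;\cong\;\mathrm{QM}(\pi_1M)/\mathrm{Hom}(\pi_1M,\mathbb R).$$

No continuity is assumed. The quasimorphisms on $\mathrm{Diff}_0(M,\Omega)$ are those in Theorem B that vanish on its fundamental group.

**Theorem C.** *For every closed connected manifold $M$ of dimension $n\ge3$, including $n=4$, the group $\mathrm{Diff}_0(M)$ is bounded and has commutator width at most $2\cdot7^{n+1}$.*

Theorem B solves the extension problem from Hamiltonian to volume-preserving isotopies.

**Corollary D.** *Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2k\ge4$, with $\Omega=\omega^k$. A homogeneous quasimorphism on $\widetilde{\mathrm{Ham}}(M,\omega)$ is pulled back from a quasimorphism on $\mathcal G(M)$ if and only if it is the pullback of some $\mathrm{Pol}_\psi$. This never holds for Shelukhin's quasimorphism or for a Calabi quasimorphism.*

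### Method

We show that a product of $m$ commutators changes by at most nine commutators when its entries are modified on sets of sufficiently small volume. This lets us replace diffeomorphisms by discontinuous piecewise affine maps. The problem then reduces to central extensions of $SL_n(\mathbb Q)$ and of alternating groups. The analogous step fails symplectically, because the universal cover of $Sp(2k,\mathbb R)$ carries the Maslov quasimorphism. One step uses Baire category, so the constant in Theorem A is not explicit.

## 2. Preliminaries

Throughout, $n\ge3$ and $[a,b]=aba^{-1}b^{-1}$.

For an $n$-manifold $X$, let $\mathcal D(X)$ be the group of compactly supported isotopies starting at the identity, modulo compactly supported homotopies with fixed ends. Its elements act on $X$ through their endpoints. By Moser's theorem with parameters, $\mathcal G(X)$ is the subgroup of $\mathcal D(X)$ consisting of the elements whose endpoint preserves $\Omega$.

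For $V\subset X$ open, we also write $\mathcal D(V)$ and $\mathcal G(V)$ for their images in $\mathcal D(X)$. An element is *supported in* $A$ if it lies in $\mathcal D(\operatorname{int}A)$. If $e$ is supported in $A$, then $geg^{-1}$ is supported in $gA$ and depends only on the map $g|_A$.

A *ball* is an open set diffeomorphic to $\mathbb R^n$. A *packing* is a finite union of disjoint smoothly embedded closed $n$-discs. In a connected manifold every packing lies in a ball. Every open set of finite volume contains packings of nearly full volume.

We use three quoted results.

**(T)** (Thurston; see [Ba, Ch. 5] and [Mc].) For connected $X$ of dimension at least three, $\mathrm{Flux}\colon\mathcal G(X)\to H_1(X;\mathbb R)$ is onto, and its kernel is the commutator subgroup.

**(D)** ([BIP, §2].) Let $H\subset G$ be groups and $F\in G$. Suppose that the subgroups $F^iHF^{-i}$, $0\le i\le m$, pairwise commute, where $m\ge1$. Then a product of $m$ commutators of $H$ is a product of two commutators of $G$. Moreover $\nu([a,b])\le4\nu(F)$ for all $a,b\in H$ and every conjugation-invariant norm $\nu$ on $G$.

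**(H)** (See [Ca, Ch. 2].) If $N$ is normal in $H$, then $0\to H^2_b(H/N)\to H^2_b(H)\to H^2_b(N)$ is exact. Coefficients are real.

**Lemma 2.1.** *Let $(X,\Omega)$ be connected and $h\in\mathcal D(X)$.*

*(a) Suppose $A$ is closed, $X\setminus A$ is connected, and $h$ preserves $\Omega$ near $A$. Then $hu\in\mathcal G(X)$ for some $u\in\mathcal D(X\setminus A)$.*

*(b) Suppose $C$ is compact, $V$ is open and connected, $hC\subset V$, and $\operatorname{vol}C<\operatorname{vol}V$. Then $hu$ preserves $\Omega$ near $C$ for some $u\in\mathcal D(h^{-1}V)$.*

*(c) Suppose $P$ is a submanifold of codimension at least two, closed as a subset. Then $hu\in\mathcal G(X)$ for some isotopy $u$ fixing $P$ pointwise.*

*Proof.* On a connected manifold, two volume forms that differ by a compactly supported form of integral zero are related by a compactly supported isotopy (Moser). For (a), apply this to $h^*\Omega$ and $\Omega$ on $X\setminus A$. For (b), the volume inequality lets us change $h^*\Omega$ on $h^{-1}V$, by a compactly supported form of integral zero, into a volume form equal to $\Omega$ near $C$.

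For (c), write $h^*\Omega-\Omega=d\eta$ with $\eta$ compactly supported. The pullback of $\eta$ to $P$ vanishes for dimension reasons. So near $P$ we have $\eta=dK\eta+Kd\eta$, where $K$ is the radial homotopy operator of a tubular neighbourhood. The form $Kd\eta$ vanishes at all points of $P$. Replace $\eta$ by $\eta-d(\beta K\eta)$, where $\beta$ is a cutoff equal to $1$ near $P$. Moser's vector field then vanishes on $P$. ∎

For a perfect group $H$, let $w(H)$ be the commutator width of its universal central extension. In any central extension of $H$, every element of the commutator subgroup is a product of $w(H)$ commutators. Let $\Lambda$ be the preimage of $SL_n(\mathbb Q)$ in the universal (double) cover of $SL_n(\mathbb R)$.

**Lemma 2.2.** *The group $\Lambda$ is perfect and $w(\Lambda)<\infty$. For $N\ge8$ we have $w(\mathrm{Alt}_N)\le2$ and $w(\Lambda\wr\mathrm{Alt}_N)\le w(\Lambda)+2$.*

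*Proof.* The kernel of $\Lambda\to SL_n(\mathbb Q)$ is generated by the commutator of lifts of $\mathrm{diag}(-1,-1,1,\dots)$ and $\mathrm{diag}(1,-1,-1,1,\dots)$. Hence $\Lambda$ is perfect and has the same universal central extension as $SL_n(\mathbb Q)$. That extension is the Steinberg group, with kernel $K_2(\mathbb Q)$ [St, Ma]. Every element of $K_2(\mathbb Q)$ is a single Steinberg symbol [Le], and a symbol $\{u,v\}=[h_{12}(u),h_{13}(v)]$ is a commutator. Also $SL_n(\mathbb Q)$ is uniformly perfect by Gaussian elimination. Thus $w(\Lambda)<\infty$.

Every element of $\mathrm{Alt}_N$ is a commutator. Its Schur multiplier has order two and is generated by the commutator of lifts of $(12)(34)$ and $(13)(24)$. So $w(\mathrm{Alt}_N)\le2$.

In the universal central extension of $\Lambda\wr\mathrm{Alt}_N$, consider the commutator subgroup of the preimage of $\Lambda^N$. Its elements are products of $w(\Lambda)$ commutators, since universal central extensions commute with finite products. The quotient by this normal subgroup is a perfect central extension of $\mathrm{Alt}_N$. ∎

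## 3. Splitting isotopies

The next proof combines the removal of crossings from [BIP, T1] with the ordering of finger moves before Whitney moves, familiar from four-dimensional pseudo-isotopy theory ([Qu, §4]; see also [GGH]).

**Lemma 3.1.** *Let $X$ be connected. Let $P,Q\subset X$ be transverse submanifolds, closed as subsets, which are finite disjoint unions of copies of $\mathbb R^p$ and $\mathbb R^q$ respectively. Assume $p,q\le n-2$ and $p+q\le n$. Then every element of $\mathcal D(X)$ is a product of seven elements, each supported in a ball, in $X\setminus P$, or in $X\setminus Q$. The same holds within $\mathcal G(X)$.*

*Proof.* Let $\mathcal B\subset\mathcal D(X)$ be the conjugation-invariant set of elements supported in a ball. Let $\mathcal D_P$ be the subgroup represented by isotopies preserving $P$ at all times, and define $\mathcal D_Q$ similarly. A compact subset of a tubular neighbourhood of $P$ or $Q$ lies in a packing. Cutting off generating vector fields in these neighbourhoods therefore gives
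$$\mathcal D_P\subset\mathcal B\cdot\mathcal D(X\setminus P),\qquad\mathcal D_Q\subset\mathcal B\cdot\mathcal D(X\setminus Q).\tag{3.1}$$
So the first assertion follows from
$$\mathcal D(X)=\mathcal B^3\,\mathcal D_Q\,\mathcal D_P.\tag{3.2}$$

*Proof of (3.2).* Let $f\in\mathcal D(X)$. At the cost of one factor in $\mathcal B$, supported near $fP$, we may assume that $fP$ is transverse to $Q$. Consider the path of submanifolds $P_t=f_tP$. By isotopy extension, its homotopy class with fixed ends determines the coset $f\mathcal D_P$. Call a path *quiet* if it is always transverse to $Q$. A quiet path is induced by an element of $\mathcal D_Q$.

A generic path is quiet except for finitely many events.

- If $p+q\le n-2$, there are no events.
- If $p+q=n-1$, an event is a crossing. Its model is $P_t=\{u=0,\ y=-t\}$, $Q=\{v=0,\ y=0\}$, with $(u,v,y)\in\mathbb R^q\times\mathbb R^p\times\mathbb R$. In either time direction it is a finger move along an arc of the $y$-axis.
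- If $p+q=n$, an event is a birth or death of two intersection points. The model of a birth is $P_t=\{u=0,\ y=x^2-t\}$, $Q=\{v=0,\ y=0\}$, with $(u,v,x,y)\in\mathbb R^{q-1}\times\mathbb R^{p-1}\times\mathbb R^2$. A birth is a finger move along an arc of the $y$-axis. Its reverse is a Whitney move along the disc $\{u=v=0,\ x^2-t\le y\le0\}$.

Call the framed arc or disc the *guide* of the move. We work up to homotopy and insertion of quiet paths. Quiet paths can be shifted past moves, because $\mathcal D_Q$ carries guides to guides. A guide may be perturbed, keeping its boundary on $P_t\cup Q$. A move can be performed inside an arbitrarily thin disc neighbourhood of its guide: in the models, change the graph function $y$ only there, and complete the move by linear interpolation, which is quiet. Hence moves from the same position with disjoint guides commute and can be performed simultaneously.

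By general position, **an arc guide can be made disjoint from all other guides at the same position**. For crossings this uses $p,q\ge1$ and $n\ge3$. For births and deaths we have $p,q\ge2$ and $n\ge4$, so the endpoints of an arc avoid the boundaries of Whitney discs, and its interior avoids the discs.

A *batch* is a collection of simultaneous finger moves in disjoint discs. It is induced by an element of $\mathcal B$. Two rules follow.

1. A batch followed by a batch is a single batch. Indeed, at the middle position, make the arcs of the second batch disjoint from the guides that undo the first.
2. A reversed batch followed by a batch can be replaced by a batch followed by a reversed batch. Indeed, seen from the middle position, both are guided by arcs, and these can be made disjoint.

These rules reduce the path to one batch, one reversed batch, and quiet paths. This proves (3.2).

*The volume-preserving case.* Let $f\in\mathcal G(X)$. By (3.1) and (3.2), we have $f=g_1\cdots g_5h$ with $h\in\mathcal D_P$ and $g_i\in\mathcal D(V_i)$, where each $V_i$ is a ball or $X\setminus Q$.

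For $i=5,4,\dots,1$ in turn, apply Lemma 2.1(c) in $V_i$. It replaces $g_i$ by $g_iu_i\in\mathcal G(V_i)$, where the isotopy $u_i$ fixes the current submanifold $g_{i+1}\cdots g_5P$. The resulting conjugate of $u_i^{-1}$ lies in $\mathcal D_P$ and is absorbed into $h$. At the end, $h\in\mathcal D_P\cap\mathcal G(X)$.

By (3.1), $h=bk$, with $b$ supported in a ball $V$ and $k\in\mathcal D(X\setminus P)$. Then $b$ preserves $\Omega$ near $P$. Lemma 2.1(a) gives $u\in\mathcal D(V\setminus P)$ with $bu\in\mathcal G(V)$. Now $h=(bu)(u^{-1}k)$ supplies the last two factors. ∎

Call a manifold *thin* if it is the interior of a compact connected $n$-manifold built from handles of index less than $n/2$.

Let $M$ be closed and connected, and fix a self-indexing Morse function. Let $S_p$ be the union of its descending manifolds of dimension at most $p$. Let $S'_q$ be the union of its ascending manifolds of dimension at most $q$. With $r=\lfloor n/2\rfloor$, the manifolds
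$$U_1=M\setminus S_r,\qquad U_2=M\setminus S'_r$$
are thin and have full measure.

**Proposition 3.2.** *Every element of $\mathcal D(M)$ is a product of at most $7^{n+1}$ conjugates of elements supported in $U_1$ or $U_2$. The same holds within $\mathcal G(M)$.*

*Proof.* Put $X_{p,q}=M\setminus(S_{p-1}\cup S'_{q-1})$, so that $X_{0,0}=M$. For $p,q\le r$, take
$$X=X_{p,q},\qquad P=S_p\setminus S_{p-1},\qquad Q=S'_q\setminus S'_{q-1}.$$
Here $r\le n-2$. Also $P$ and $Q$ can meet only at critical points, where they are transverse. So Lemma 3.1 applies, with $X\setminus P=X_{p+1,q}$ and $X\setminus Q=X_{p,q+1}$. After at most $2r+1\le n+1$ iterations, every factor is supported in a ball, in $U_1$, or in $U_2$.

Finally, a closed disc can be moved into any connected open set of full measure. By Lemma 2.1(b) and then (a), this can be done preserving volume. ∎

**Proof of Theorem C.** Thin manifolds are portable in the sense of [BIP]. By the theorems on portable manifolds in [BIP, §1], each $\mathrm{Diff}_0(U_i)$ is bounded and has commutator width at most two. Apply Proposition 3.2. ∎

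## 4. Modifications on sets of small volume

In this section $U$ is connected and has finite volume. Let $\mathrm{Fr}\,U$ be its bundle of positively oriented frames.

A *marked map* is a volume-preserving diffeomorphism $f$ between open subsets of $U$, together with a *marking*. The marking assigns to each frame $\xi$ over the domain a homotopy class of paths in $\mathrm{Fr}\,U$ from $\xi$ to $Df(\xi)$, depending continuously on $\xi$. Markings compose by concatenation.

Let $\mathcal F(U)$ be the group of marked maps defined on open sets of full measure. Two of them are identified if they agree on such a set. Let $|f|$ be the volume of the complement of the open set where $f$ is *trivial*, meaning locally the identity with trivial marking. This is a conjugation-invariant norm, and we give $\mathcal F(U)$ the associated metric.

An isotopy marks its endpoint. So there is a homomorphism $\mathcal G(U)\to\mathcal F(U)$, along which we pull back $|\cdot|$.

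**Lemma 4.1.** *Let $D\subset U$ be a packing.*

*(a) A marked map defined near $D$ agrees near $D$ with an element of $\mathcal G(U)$. Hence $\mathcal G(U)$ has dense image in $\mathcal F(U)$.*

*(b) If $e\in\mathcal G(U)$ is trivial near $D$, then $e\in\mathcal G(U\setminus D)$.*

*(c) Let $V\subset U$ be open, connected and of full measure, with $\pi_1V\to\pi_1U$ onto. Then $\mathcal G(V)$ is dense in $\mathcal G(U)$.*

*Proof.* Enlarge $D$ slightly, and let $k$ be its number of discs. The space of orientation-preserving embeddings $D\to U$ is homotopy equivalent to the space of $k$ frames at distinct points. Since $n\ge3$, the latter space is connected and has the same fundamental group as $(\mathrm{Fr}\,U)^k$. Thus a marking of $f|_D$ is the same as a homotopy class of paths of embeddings from the inclusion to $f|_D$. Isotopy extension now gives (b). Together with Lemma 2.1(a), it gives (a).

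For (c), let $f\in\mathcal G(U)$ and choose a packing of nearly full volume in $V\cap f^{-1}V$. Since $\pi_1\mathrm{Fr}\,V\to\pi_1\mathrm{Fr}\,U$ is onto, the marking on each disc can be represented in $\mathrm{Fr}\,V$. Apply (a) in $V$. ∎

Now assume that $U=\operatorname{int}\overline U$ is thin. A *core* is the image of an embedding $\overline U\to U$ that is isotopic, through embeddings into $\overline U$, to the identity. We use the following elementary properties.

- Every compact set lies in the interior of a core, and $\mathcal D(U)$ acts transitively on cores.
- There are two disjoint cores, by general position for a spine of dimension less than $n/2$.
- A core has connected boundary. So removing finitely many disjoint cores from a connected open set containing them leaves it connected.
- If $A,A'$ are cores with $\operatorname{vol}A<\operatorname{vol}A'$, then an element of $\mathcal G(U)$ carries $A$ into $\operatorname{int}A'$. This follows from Lemma 2.1(b) and (a).

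**Lemma 4.2.** *For every $m$ there are a core $A_0$ and $F\in\mathcal G(U)$ such that $A_0,FA_0,\dots,F^mA_0$ are pairwise disjoint.*

*Proof.* Take disjoint cores $A,A'$ inside a core $A''$, and $h\in\mathcal D(U)$ with $hA''=A'$. The sets $h^iA$, $i\ge0$, are pairwise disjoint. For small $\varepsilon>0$, choose a volume form $\Omega'$ equal to $\varepsilon h^i_*\Omega$ near $h^iA$ for $0\le i\le m$, such that $\Omega'-\Omega$ has compact support and integral zero. Apply Lemma 2.1(a) to $\Omega'$ and the set $A\cup\dots\cup h^{m-1}A$. Then transport the result to $\Omega$ by Moser's theorem. ∎

**Lemma 4.3.** *If $e\in\mathcal G(U)$ and $|e|<\delta$, then $e$ is a product of seven elements of $\mathcal G(U)$, each supported in a core of volume less than $\delta$.*

*Proof.* By Lemma 4.1(b), $e\in\mathcal G(W)$, where $W=U\setminus D$ is the complement of a packing and $\operatorname{vol}W<\delta$.

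Packings with the same number of discs are ambient isotopic. So, for a suitable collar of $\partial\overline U$, the discs of $D$ are standard discs in disjoint vertical boxes of the collar. Join each disc to $\partial\overline U$ by two disjoint vertical arcs. This gives two disjoint systems of open arcs $P,Q\subset W$.

The complement of an open regular neighbourhood of $\partial\overline U\cup P\cup D$ is a core. Hence every compact subset of $W\setminus P$ lies in the interior of a core contained in $W$. The same holds for $W\setminus Q$. It also holds for every ball in $W$, since a disc can be isotoped within $W$ into such a core. Apply Lemma 3.1 to $W$ with $p=q=1$. ∎

**Lemma 4.4.** *For every $m$ there is $\delta>0$ such that*
$$\mathrm{cl}\big([e_1,g_1]\cdots[e_m,g_m]\big)\le9$$
*whenever $e_i,g_i\in\mathcal G(U)$ and $|e_i|<\delta$ for all $i$.*

*Proof.* Take $A_0$ from Lemma 4.2 for the integer $7m$. Put $V=\operatorname{int}A_0$ and choose $\delta$ with $28m\delta<\operatorname{vol}V$. Let $z$ be the given product, so that $|z|<2m\delta$.

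Apply Lemma 4.3 to $z$ and to each $e_i$. Using the identity $[ab,g]=[aba^{-1},aga^{-1}][a,g]$ and renaming, we obtain
$$z=z_1\cdots z_7=\prod_{i=1}^{7m}[e_i,g_i].$$
Here $z_k$ is supported in a core $A'_k$ of volume less than $2m\delta$, and $e_i$ is supported in a core $A_i$ of volume less than $\delta$. The union $C$ of all the $A'_k$, $A_i$ and $g_iA_i$ (for $i\ge1$) has volume less than $\operatorname{vol}V$.

By Lemma 2.1(b), there is $\sigma\in\mathcal D(U)$ that preserves $\Omega$ near $C$ and carries into $V$ both $C$ and the supports of isotopies representing the $g_i$.

The element $\bar e_i=\sigma e_i\sigma^{-1}$ lies in $\mathcal G(V)$. The element $\sigma g_i\sigma^{-1}\in\mathcal D(V)$ preserves $\Omega$ near $\sigma A_i$. By Lemma 2.1(a), it agrees there with some $\bar g_i\in\mathcal G(V)$. Therefore
$$\sigma z\sigma^{-1}=\prod_{i=1}^{7m}[\bar e_i,\bar g_i].$$
By (D), this is a product of two commutators of $\mathcal G(U)$.

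By Lemma 2.1(a) again, $\sigma$ agrees near $A'_k$ with some $u_k\in\mathcal G(U)$. So $\sigma z\sigma^{-1}=\prod_{k=1}^7u_kz_ku_k^{-1}$. This differs from $z=\prod z_k$ by seven commutators of $\mathcal G(U)$. ∎

## 5. Uniform perfectness for the ball

**Theorem 5.1.** *There is $C_0=C_0(n)$ such that $\mathcal G(B)$ has commutator width at most $C_0$ for every ball $B$ of finite volume.*

By Greene–Shiohama [GS] and rescaling, we may take $B=I=(0,1)^n$ with Lebesgue measure. Write $G=\mathcal G(I)$ and $\mathcal F=\mathcal F(I)$. For a $2m$-tuple $a$ in a group, put
$$\mathrm{com}(a)=[a_1,a_2]\cdots[a_{2m-1},a_{2m}].$$

### 5.1. A central extension

Let $\mathbf G$ be the group of all sequences in $G$. Let $\mathbf N$ be the normal subgroup of sequences with $|e_j|\to0$. For a subgroup $H\subset\mathcal F$, let $H^*$ be the group of sequences in $H$ modulo those tending to the identity. We regard $H$ as the constant sequences in $H^*$. By density, $\mathcal F^*=\mathbf G/\mathbf N$. Hence
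$$E=\mathbf G/[\mathbf N,\mathbf G]\longrightarrow\mathcal F^*$$
is a central extension. In particular, a tuple $a$ in $\mathcal F^*$ determines an element $\mathrm{com}(a)\in E$.

For $x\in E$, let $\|x\|\in\{0,1,\dots,\infty\}$ be the minimum of $\limsup_j\mathrm{cl}(x_j)$ over all representatives $(x_j)$ of $x$. This function is subadditive. By Lemma 4.4, **every** representative satisfies
$$\limsup_j\mathrm{cl}(x_j)\le\|x\|+9.\tag{5.1}$$

For a subgroup $H\subset\mathcal F^*$, let $\widehat H$ be the commutator subgroup of its preimage in $E$. Put $\|H\|=\sup_{x\in\widehat H}\|x\|$.

**Lemma 5.2.** *(a) Let $N$ be normal in $H\subset\mathcal F^*$, with $N$ and $H/N$ perfect. Then $\|H\|\le\|N\|+w(H/N)$.*

*(b) Let $H_j\subset\mathcal F$ be subgroups with $\|H_j\|\le C$. Then the group $H\subset\mathcal F^*$ of classes of sequences $h_j\in H_j$ satisfies $\|H\|\le C+9$.*

*Proof.* (a) The group $\widehat N$ maps onto $N$ and is normal in the preimage of $H$. The quotient is a central extension of $H/N$. So every element of $\widehat H$ is a product of an element of $\widehat N$ and $w(H/N)$ commutators.

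(b) Let $a_j\in H_j^{2m}$. For fixed $j$, apply (5.1) to a sequence of tuples in $G$ converging to $a_j$. It yields $b_j\in G^{2m}$ within $1/j$ of $a_j$ with $\mathrm{cl}(\mathrm{com}(b_j))\le C+9$. The sequence $(\mathrm{com}(b_j))_j$ represents $\mathrm{com}(a)$. ∎

### 5.2. Piecewise affine maps

The group $\Gamma=\mathbb Q^n\rtimes\Lambda$ acts on $\mathbb R^n$ by marked affine maps. A *translation* will mean an element of $\mathbb Q^n\subset\Gamma$. The *$q$-cubes* are the $q^n$ cubes of the standard subdivision of $I$, where $q\ge2$. Consider the following subgroups of $\mathcal F$:

- $\mathcal K$ consists of the maps given locally, on an open set of full measure, by elements of $\Gamma$.
- $\mathcal T\subset\mathcal K$ consists of the maps given locally by translations.
- $\mathcal T_q\subset\mathcal T$ consists of the maps preserving each $q$-cube.
- $\mathcal A_q\subset\mathcal T$ is the alternating group permuting the $q$-cubes by translations.

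We use the following fact.

**(∗)** Two bounded open sets of equal volume have open subsets of full measure that are related by a bijection given locally by translations.

To see this, choose in both sets the same number of closed dyadic cubes of one size, covering at least half the volume. Match their interiors, delete the cubes, and repeat.

In particular, consider an injective map from a finite union of closed cubes in $I$ into $I$, given locally by $\Gamma$. By (∗), it extends to an element of $\mathcal K$.

**Proposition 5.3.** $\|\mathcal K^*\|<\infty$.

*Proof. Step 1: translations.* Take finitely many elements of $\mathcal T$. Off a set of arbitrarily small volume, they are given by finitely many translations on finitely many rational cubes. So they can be approximated arbitrarily well by elements of a common $\mathcal A_p$, with $p$ large and sufficiently divisible. (Correct the sign by one transposition.) Lemmas 2.2 and 5.2 give $\|\mathcal A_p\|\le2$, and hence
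$$\|\mathcal T^*\|\le11.$$
The same approximation works inside each $q$-cube. Every even permutation of at least five objects is a commutator of even permutations. Therefore:
$$\text{every element of }\mathcal T_q\text{ is a limit of single commutators of }\mathcal T_q.\tag{5.2}$$
In particular, $\mathcal T_q^*$ is perfect.

*Step 2: wreath products.* Let $\mathcal W_q\subset\mathcal K$ consist of the maps that permute the $q$-cubes by an even permutation and whose $\Lambda$-component is constant on each $q$-cube. By (∗), every choice of permutation and components occurs. Thus
$$\mathcal W_q/\mathcal T_q\cong\Lambda\wr\mathrm{Alt}_{q^n}.$$
The group $\mathcal W_q$ normalizes $\mathcal T_q^*$ and meets it in $\mathcal T_q$. Apply Lemma 5.2(a) to $\mathcal T_q^*\subset\mathcal T_q^*\mathcal W_q$. With Lemma 2.2, this gives $\|\mathcal W_q\|\le w(\Lambda)+13$ for every $q$. By Lemma 5.2(b), the group $\mathbf W\subset\mathcal K^*$ of classes of sequences $(w_q)_q$ with $w_q\in\mathcal W_q$ satisfies $\|\mathbf W\|<\infty$.

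*Step 3: short translations.* Let $\mathbf P\subset\mathcal K^*$ be the group of classes of sequences $(p_j)$ with the following property: off a set of volume $o(1)$, the map $p_j$ is locally a translation through a distance that is uniformly $o(1)$.

Every $k\in\mathcal K$ normalizes $\mathbf P$. Indeed, there are finitely many disjoint closed cubes of nearly full total volume, near each of which $k$ is a single element of $\Gamma$. On these cubes $k$ conjugates short translations to short translations.

Let $(p_j)$ represent an element of $\mathbf P$, and let $q_j\to\infty$ slowly enough. Then $p_j$ keeps all points outside a set of volume $o(1)$ in their own $q_j$-cube. Using (∗) in each such cube, we can modify $p_j$ on a set of volume $o(1)$ so that $p_j\in\mathcal T_{q_j}$. Conversely, every sequence in the groups $\mathcal T_{q_j}$ defines an element of $\mathbf P$. Hence $\mathbf P\subset\mathcal T^*$, and $\mathbf P$ is perfect by (5.2).

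*Step 4: $\mathcal K\subset\mathbf P\mathbf W$.* We use Lax's approximation argument [La]. Let $k\in\mathcal K$. By Hall's marriage theorem, there is a permutation $\pi$ of the $q$-cubes with $\operatorname{vol}(kQ\cap\pi Q)>0$ for every $q$-cube $Q$. If $\pi$ is odd, change it on two cubes.

Choose $w_q\in\mathcal W_q$ with permutation $\pi$. Give it the same $\Lambda$-component as $k$ on each cube $Q$ where $k$ is a single element of $\Gamma$. For such $Q$, apart from the two exceptional cubes, $w_qk^{-1}$ is locally on $kQ$ a translation through a distance at most $\operatorname{diam}kQ+\operatorname{diam}Q$. Off a set of arbitrarily small volume, this distance is $O(1/q)$. Hence $(w_qk^{-1})_q\in\mathbf P$.

*Conclusion.* Let $k$ be a $2m$-tuple in $\mathcal K$, and let $w$ be the corresponding tuple in $\mathbf W$. By Step 3, the group $\widehat{\mathbf P}$ maps onto $\mathbf P$ and is normalized by the preimage of $\mathcal K$. Therefore $\mathrm{com}(k)\in\widehat{\mathbf P}\cdot\mathrm{com}(w)$, and
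$$\|\mathcal K\|\le11+\|\mathbf W\|.$$
Apply Lemma 5.2(b) once more. ∎

### 5.3. Linearization

Let $\rho_j(x)=jx$. Call a sequence of isotopies $s_{j,t}$ *microscopic* if the rescaled isotopies $\rho_js_{j,t}\rho_j^{-1}$ are generated by vector fields $X_{j,t}$ with $\iota_{X_{j,t}}\mathrm{vol}=d\alpha_{j,t}$, where the potentials satisfy two conditions:

- $\alpha_{j,t}$ is supported in $\rho_jC$, for a compact set $C\subset I$ independent of $j$ and $t$;
- $\alpha_{j,t}$ and each of its spatial derivatives tend to zero, uniformly in space and time.

If $s_t$ and $s'_t$ have potentials $\alpha_t$ and $\alpha'_t$, then $s_ts'_t$ has potential $\alpha_t+(s_t)_*\alpha'_t$, and $s_t^{-1}$ has potential $-s_t^*\alpha_t$. So microscopic sequences define a subgroup $\mathbf S\subset\mathbf G$. For fixed $a\in G$, each derivative of positive order of $\rho_ja^{\pm1}\rho_j^{-1}$ is bounded independently of $j$. Hence $G$ normalizes $\mathbf S$.

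**Lemma 5.4.** *There is $C_1$ such that $\limsup_j\mathrm{cl}(s_j)\le C_1$ for all $(s_j)\in\mathbf S$.*

*Proof.* For a compact cube $J\subset I$, consider the volume-preserving diffeomorphisms equal to the identity outside $J$, with the $C^\infty$ topology. Let $\mathcal P_J$ be the Polish group of continuous paths in this group that start at the identity.

Fix $J=[\frac1{16},\frac{15}{16}]^n$. For an integer $m$ and a compact cube $J'\supset J$, consider the paths in $\mathcal P_J$ that are homotopic with fixed ends, with support in $J'$, to a product of $m$ commutators of $\mathcal P_{J'}$. They form an analytic set, since it is the projection of a closed subset of a Polish space. By (T), countably many such sets cover $\mathcal P_J$. So one of them, $Z$, is non-meagre. Analytic sets have the Baire property, and Pettis's theorem [Ke, 9.9] shows that $Z^{-1}Z$ is a neighbourhood of the identity. Thus $\mathrm{cl}\le N$ on a neighbourhood of the identity in $\mathcal P_J$, for some $N$.

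We now use the standard fragmentation by potentials [Ba]. Choose a $\mathbb Z^n$-periodic partition of unity $\lambda_1,\dots,\lambda_{2^n}$, with $\lambda_k$ supported in $v_k+\mathbb Z^n+[\frac18,\frac78]^n$, where $v_k\in\{0,\frac12\}^n$. In the rescaled coordinates, let $s^{(k)}_t$ have potential $(\lambda_1+\dots+\lambda_k)\alpha_{j,t}$. Then $(s_t^{(k-1)})^{-1}s_t^{(k)}$ has potential $(s_t^{(k-1)})^*(\lambda_k\alpha_{j,t})$.

For large $j$, this isotopy is a product of isotopies supported in translates of $J$ by $v_k+\mathbb Z^n$. The corresponding translates of $I$ are disjoint and lie in $\rho_jI$. The factors tend to the trivial isotopy uniformly, so each is eventually a product of $N$ commutators in its own translate of $I$. Commutators in disjoint cubes combine into a single commutator. So $C_1=2^nN$ works. ∎

**Lemma 5.5.** *For every $a\in G$ there is $(s_j)\in\mathbf S$ such that the class of $(as_j)$ in $\mathcal F^*$ lies in $\mathcal K^*$.*

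*Proof.* Fix an isotopy representing $a$, extended by the identity to $\mathbb R^n$. On the $j$-cubes missing its support, let $s_j$ be trivial. For any other $j$-cube $Q$, with centre $x$, choose $\gamma_Q\in\Gamma$ whose value and marked derivative at $x$ are within $j^{-2}$ of those of $a$. This is possible because $SL_n(\mathbb Q)$ is dense in $SL_n(\mathbb R)$.

In the coordinate $y=j(\,\cdot-x)$, the map $u=a^{-1}\gamma_Q$ tends to the identity in $C^\infty([-1,1]^n)$, uniformly in $Q$. Write $u(y)=u(0)+Du(0)\,v(y)$ and put
$$u_t(y)=t\,u(0)+\exp\big(t\log Du(0)\big)\,\frac{v(ty)}{t}.$$
This extends smoothly to $t=0$. It is a path of volume-preserving embeddings from the inclusion to $u$. Its generating vector field is divergence-free and tends to zero in $C^\infty$ on $Q=[-\frac12,\frac12]^n$. The Poincaré lemma supplies potentials tending to zero in $C^\infty$.

Fix $\eta>0$. Multiply these potentials by a fixed bump function supported in $\operatorname{int}Q$ and equal to $1$ near the concentric cube $(1-\eta)Q$. Doing this in all the cubes gives a microscopic sequence. For large $j$ it satisfies $as_j=\gamma_Q$ on $(1-\eta)Q$. The markings also agree, because the isotopy $s_j$ is $C^1$-small.

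Now let $\eta=\eta_j\to0$ so slowly that the sequence remains microscopic. By (∗), $as_j$ agrees with an element of $\mathcal K$ off a set of volume $o(1)$. ∎

**Proof of Theorem 5.1.** Let $f\in G$. By (T), $f=\mathrm{com}(a)$ for some tuple $a$. Choose $s^i\in\mathbf S$ for each entry $a_i$ by Lemma 5.5, and put $b_i=a_is^i\in\mathbf G$. Since $G$ normalizes $\mathbf S$, we have $f\in\mathbf S\cdot\mathrm{com}(b)$. Lemma 5.4 and (5.1) give
$$\mathrm{cl}(f)\le C_1+\|\mathcal K^*\|+9.$$
This bound is independent of $f$, and it is finite by Proposition 5.3. ∎

## 6. Proof of Theorem A

Every thin or closed connected manifold contains a ball of full measure: take the basin of the minimum of an exhausting Morse function with a single local minimum.

**Proposition 6.1.** *Let $U$ be thin, simply connected and of finite volume. Then $\mathcal G(U)$ has commutator width at most $C_0+9$ and is bounded.*

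*Proof.* Let $B\subset U$ be a ball of full measure. By (T), any element of $\mathcal G(U)$ is $\mathrm{com}(a)$ for some $2m$-tuple $a$. By Lemma 4.1(c), there are tuples $b$ in $\mathcal G(B)$ arbitrarily close to $a$.

Change the entries one at a time, using $[ex,y]=[e,xyx^{-1}][x,y]$ and its inverse. This writes $\mathrm{com}(a)\,\mathrm{com}(b)^{-1}$ as a product of $2m$ commutators $[e,g]$ with $|e|$ arbitrarily small. Lemma 4.4 and Theorem 5.1 give the bound $C_0+9$.

Now let $\nu$ be a conjugation-invariant norm. Take $A_0$ and $F$ from Lemma 4.2 with $m=1$, and put $\delta=\operatorname{vol}A_0$. The width bound applies also to $\operatorname{int}A_0$. By (D), $\nu\le4(C_0+9)\nu(F)$ on $\mathcal G(\operatorname{int}A_0)$. Every core of volume less than $\delta$ can be moved into $A_0$ by $\mathcal G(U)$. So Lemma 4.3 shows that $\nu$ is bounded on $\{e:|e|<\delta\}$.

It remains to write each $f\in\mathcal G(U)$ as a product of a bounded number of such elements. Fix disjoint packings $D_1,\dots,D_N$, each of volume less than $\delta/3$, whose union has complement of volume less than $\delta$.

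Suppose that $f$ is trivial near $D_1\cup\dots\cup D_{i-1}$. This union is disjoint from $D_i\cup fD_i$. Enlarge it to a packing $D'$, still disjoint from $D_i\cup fD_i$, with $\operatorname{vol}(U\setminus D')<\delta$. By Lemma 4.1(a), some $g\in\mathcal G(U)$ is trivial near $D'$ and agrees with $f$ near $D_i$ as a marked map. Then $|g|<\delta$, and $g^{-1}f$ is trivial near $D_1\cup\dots\cup D_i$. By induction, $N+1$ factors suffice. ∎

Proposition 6.1 includes the ball. For closed simply connected $M$, combine it with Proposition 3.2 as follows.

- If $n\ge5$, the complements of $U_1$ and $U_2$ have codimension at least three. So $U_1$ and $U_2$ are simply connected.
- If $n=4$, each $U_i$ has a graph as spine, and this graph can be isotoped into a ball of $M$. So every element supported in $U_i$ is supported in a ball. By Lemma 2.1, it is conjugate into $\mathcal G(B)$ for a fixed ball $B$ of full measure.
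- If $n=3$, then $M=S^3$ by Perelman's theorem. Choose a Morse function with two critical points. Then $U_1$ and $U_2$ are balls.

Both conclusions pass to the quotient $\mathrm{Diff}_0(M,\Omega)$. This proves Theorem A. ∎

## 7. Classification of quasimorphisms

By Theorem 5.1, every homogeneous quasimorphism vanishes on all elements supported in a ball. For a function $\phi$ on a group, write $\partial\phi(f,g)=\phi(f)+\phi(g)-\phi(fg)$.

**Proposition 7.1.** *Let $U$ be thin and of finite volume, and let $\phi\in\mathrm{QM}(\mathcal G(U))$.*

*(a) If $V$ is as in Lemma 4.1(c) and $\phi$ vanishes on $\mathcal G(V)$, then $\phi=0$.*

*(b) If $\pi_1U$ is free, then $\phi-\mathrm{Pol}_\psi$ is a homomorphism for some $\psi\in\mathrm{QM}(\pi_1U)$.*

*Proof.* We first show that $c=\partial\phi$ is uniformly continuous. Let $\Delta=\sup|c|$.

We have $(fe)^k=f^ke^kz$, where $z$ is a product of $k$ commutators $[e',g]$ with $|e'|=|e|$. If $|e|$ is small in terms of $k$, Lemma 4.4 gives $\mathrm{cl}(z)\le9$, so $|\phi(z)|\le17\Delta$. By homogeneity,
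$$|c(f,e)|\le19\Delta/k .$$
Thus $c(f,e)\to0$ as $|e|\to0$, uniformly in $f$. Conjugation invariance of $\phi$ gives
$$c(fe,g)-c(f,g)=c(fg,g^{-1}eg)-c(f,e),$$
and also $c(f,g)=c(g,f)$. This proves uniform continuity.

Hence $c$ extends to a continuous bounded cocycle on $\mathcal F(U)$. The extension is conjugation-invariant and vanishes on every cyclic subgroup.

(a) By density, $c=0$. So $\phi$ is a homomorphism, and by (T) it factors through the flux. The flux is already surjective on $\mathcal G(V)$, so $\phi=0$.

(b) Rescale so that $\operatorname{vol}U=1$. Let $B$ be a ball of full measure as in Section 6, identified with $I$ in a volume-preserving way. Use gradient lines in $B$ to define $\gamma(f,x)$. Markings extend $\gamma$ to $\mathcal F(U)$. We compose paths so that
$$\gamma(fg,x)=\gamma(f,gx)\,\gamma(g,x).$$
Both $\gamma$ and $c$ are trivial on the image of $\mathcal F(B)$. For $c$, this follows from Theorem 5.1 and density.

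Let $L\subset\mathcal F(U)$ be the normal subgroup of marked maps whose underlying map is the identity. Put $\Pi=\pi_1\mathrm{Fr}\,U$. This is a central extension of $\pi_1U$ by the image of $\pi_1\mathrm{Fr}\,B=\mathbb Z/2$. Paths in $\mathrm{Fr}\,B$ therefore identify $L$ with the group of locally constant $\Pi$-valued functions on open subsets of full measure of $B$. Moreover $\mathcal F(B)$ surjects onto $\mathcal F(U)/L$. To see this, restrict a given map $f$ to disjoint open cubes filling $B\cap f^{-1}B$ up to a null set, and choose markings there.

We compute $c$ on $L$. On an abelian subgroup, $c$ is the coboundary of a bounded function. That function is additive on cyclic subgroups, so it is zero. Thus $c$ vanishes on commuting pairs. The cocycle identity then gives
$$c(ab,a'b')=c(a,a')+c(b,b')$$
whenever $a,a'$ commute with $b,b'$.

Let $\kappa$ be the restriction of $c$ to the constant functions $\Pi\subset L$. The $q^n$ copies of $\Pi$ supported on the individual $q$-cubes commute with each other and are conjugate. So $c$ restricts to $q^{-n}\kappa$ on each of them. By additivity and continuity,
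$$c(u,u')=\int_B\kappa(u(x),u'(x))\,dx\qquad(u,u'\in L).$$

Since $\pi_1U$ is free, $H^2(\Pi;\mathbb R)=0$. Hence $\kappa=\partial\psi$ for some function $\psi$. As $\kappa$ is bounded and vanishes on cyclic subgroups, $\psi$ is a homogeneous quasimorphism. It therefore factors through $\pi_1U$. Define a bounded cocycle on $\mathcal F(U)$ by
$$c_\psi(f,g)=\int_B\partial\psi\big(\gamma(f,gx),\gamma(g,x)\big)\,dx .$$

The difference $c-c_\psi$ vanishes on $L$. By (H), its bounded class comes from $\mathcal F(U)/L$. It also vanishes on $\mathcal F(B)$, which surjects onto this quotient. By (H) again, the class is zero. Consequently the function
$$f\mapsto\phi(f)-\int_B\psi(\gamma(f,x))\,dx$$
on $\mathcal G(U)$ is a homomorphism plus a bounded function. Homogenizing proves (b). ∎

**Proof of Theorem B.** Let $T$ be a tubular neighbourhood of an embedded loop $\ell$, and let $v\in\mathbb R$. Choose $f\in\mathcal G(T)$ with flux $v[\ell]$. Any $\psi\in\mathrm{QM}(\pi_1M)$ is a homomorphism on $\pi_1T=\mathbb Z$, so
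$$(\mathrm{Pol}_\psi+\chi\circ\mathrm{Flux})(f)=v\,\psi(\ell)+\chi(v[\ell]).\tag{7.1}$$
Every conjugacy class in $\pi_1M$ is represented by an embedded loop. Taking $v=1$ therefore recovers $\psi$, and then $\chi$ is determined. This proves uniqueness.

For existence, let $\phi\in\mathrm{QM}(\mathcal G(M))$. The manifold $Y=M\setminus S'_{n-2}$ has only handles of index $0$ and $1$. So it is thin and has free fundamental group. By Proposition 7.1(b) and (T),
$$\phi|_{\mathcal G(Y)}=\mathrm{Pol}_\psi+\chi\circ\mathrm{Flux},$$
with $\psi\in\mathrm{QM}(\pi_1Y)$ and $\chi$ additive on $H_1(Y;\mathbb R)$. By moving a linear function from $\chi$ into $\psi$, we may assume that $\chi$ vanishes on integral classes.

Let $N$ be the kernel of the surjection $\pi_1Y\to\pi_1M$. It is normally generated by the meridians of the $(n-2)$-dimensional ascending manifolds. So an element of $N$ is represented by a loop in $Y$ near a wedge of embedded arcs with small meridian discs attached. A regular neighbourhood of this set is a ball in $M$. Perturb the loop to an embedded loop $\ell$ in the intersection of $Y$ with this ball. Since $\phi$ vanishes on balls, formula (7.1), applied in $Y$, gives
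$$v\,\psi(\ell)+\chi(v[\ell])=0\qquad\text{for all }v\in\mathbb R.$$

Taking $v=1$ shows that $\psi|_N=0$, so $\psi$ descends to $\pi_1M$. It follows that $\chi$ vanishes on the real span of the classes of $N$. So $\chi$ descends to $H_1(M;\mathbb R)$, where it vanishes on integral classes.

Now $\phi'=\phi-\mathrm{Pol}_\psi-\chi\circ\mathrm{Flux}$ is a homogeneous quasimorphism on $\mathcal G(M)$ that vanishes on $\mathcal G(Y)$. The complement of $U_i\cap Y$ in $U_i$ has codimension at least two. So Proposition 7.1(a), with $V=U_i\cap Y$, shows that $\phi'$ vanishes on $\mathcal G(U_i)$ for $i=1,2$. By Proposition 3.2, $\phi'$ is bounded, and hence zero.

Finally, by (T), every homomorphism $\mathcal G(M)\to\mathbb R$ has a decomposition in which $\psi$ is a homomorphism. Together with uniqueness, this gives the stated isomorphism. ∎

**Proof of Corollary D.** An extension can be homogenized without changing its pullback, so Theorem B applies to it. Hamiltonian isotopies have zero volume flux, which gives the first assertion.

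Every $\mathrm{Pol}_\psi$ vanishes on isotopies supported in a Darboux ball. A Calabi quasimorphism restricts to the Calabi homomorphism on small balls, so it does not vanish there. Shelukhin's quasimorphism restricts to a non-zero multiple of the Barge–Ghys quasimorphism plus a multiple of the Calabi homomorphism, and this restriction is non-zero [Sh]. ∎
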